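\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Sing}{\operatorname{Sing}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The optimal rate of phase separation]
{The optimal rate of phase separation in a singularly perturbed problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every bounded nonnegative solution of
\[\Delta u_i=\beta u_i\sum_{j\neq i}u_j^2,\quad 1\leq i\leq N,\]
lies locally within $C\beta^{-1/4}$ of a segregated harmonic map, in the uniform norm. The exponent is optimal. The estimate holds in all dimensions, for any number of components, and across the singular set of the interface. For the Dirichlet problem with an interface transversal to the boundary, we identify the term of order $\beta^{-1/4}$ in the solution, in the position of the interface and in the energy.
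\end{abstract}

\maketitle

\section{Main result}

This paper grew out of the work of Soave and Zilio \cite{SZ2} and of Wang \cite{W3} on nonnegative solutions $u=(u_1,\dots,u_N)$ of
\begin{equation}\label{eq}
\Delta u_i=\beta u_i\sum_{j\neq i}u_j^2,\quad 1\leq i\leq N,
\end{equation}
in domains of $\R^n$, where $n,N\geq2$. We ask how far such a solution is from being segregated and harmonic.

For $y\in\R^N$ put $|y|=\sum_i|y_i|$ and $\widehat y_i=y_i-\sum_{j\neq i}y_j$. Let $\Sigma$ be the union of the $N$ nonnegative coordinate half-axes. Let $\cS(\Omega)$ be the class of continuous maps $h:\Omega\to\Sigma$ such that every $\widehat h_i$ is superharmonic. These are the harmonic maps into the tree $\Sigma$, see \cite{CTV,CL}.

As $\beta\to+\infty$, bounded solutions of \eqref{eq} subconverge to such a map $h$ \cite{CL,NTTV,TT,DWZ}. If $h\not\equiv0$, its zero set consists of a hypersurface $\Reg(h)$ and a closed set $\Sing(h)$ of dimension at most $n-2$. Near $\Reg(h)$, the other components are exponentially small compared with the two that meet there \cite{SZ2}, and the interface between these two is a uniformly Lipschitz graph \cite{W3}. The convergence itself is obtained by compactness, which gives no rate.

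The central theorem of the paper supplies the rate. It assumes neither flatness nor minimality.

\begin{thm}\label{thm1}
There is a constant $C=C(n,N)$ with the following property. For every $\beta>0$ and every nonnegative solution $u$ of \eqref{eq} in $B_{2R}$, there exists $h\in\cS(B_R)$ such that
\[
\sup_{B_R}|u-h|\leq C\beta^{-1/4}\Big(\frac1R\sup_{B_{2R}}|u|\Big)^{1/2}.
\]
\end{thm}

Here $h$ depends on $u$. For the Dirichlet problem it can be fixed. Let $\Omega$ be a bounded $C^2$ domain, let $h\in\cS(\Omega)$ be Lipschitz on $\overline\Omega$, and put $\Gamma=\{x\in\overline\Omega:h(x)=0\}$. Assume that for some $\theta\in(0,1]$, all $x\in\partial\Omega$ and all $0<t<r$,
\begin{equation}\label{trans}
\cH^{n-1}\big(\{y\in\partial\Omega\cap B_r(x):\dist(y,\Gamma)<t\}\big)\leq C(t/r)^\theta r^{n-1}.
\end{equation}
This holds, for instance, if near $\partial\Omega$ the set $\Gamma$ lies in finitely many $C^1$ hypersurfaces transversal to $\partial\Omega$. Interior singularities are not restricted.

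\begin{thm}\label{thm2}
Under these assumptions there is $C=C(\Omega,h)$ such that every nonnegative solution $u_\beta\in C(\overline\Omega)$ of \eqref{eq} with $u_\beta=h$ on $\partial\Omega$ satisfies
\[\sup_\Omega|u_\beta-h|\leq C\beta^{-1/4}.\]
\end{thm}

To describe the leading error we need the one dimensional profile of \cite{BLWZ,BTWW}. This is the positive solution of
\[
P''=PQ^2,\qquad Q(t)=P(-t),\qquad P(t)=t+\kappa+o(1)\ \text{ as }t\to+\infty,
\]
where $\kappa>0$ is a universal constant. Write $\Omega_i=\{h_i>0\}$. At a point of $\Reg(h)$ between $\Omega_i$ and $\Omega_j$, the function $\ell=h_i-h_j$ is harmonic. We set $p=|\nabla\ell|$, $\nu=\nabla\ell/p$, and let $H=\operatorname{div}\nu$ be the mean curvature. By the Cauchy--Kovalevskaya theorem there is, near this point, a harmonic function $g$ with
\begin{equation}\label{g}
g=p^{1/2},\qquad \partial_\nu g=-\tfrac13Hp^{1/2}\qquad\text{on }\{\ell=0\}.
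\end{equation}

\begin{thm}\label{thm3}
Let $u_\beta$ be as in Theorem \ref{thm2}, and let $\e=\beta^{-1/4}\to0$.
\begin{enumerate}
\item[(i)] $\e^{-1}(u_{i,\beta}-h_i)\to\phi_i$ locally uniformly in $\Omega_i$. The $\phi_i$ are the only bounded harmonic functions on the sets $\Omega_i$ which vanish on $\partial\Omega\setminus\Gamma$, are $C^1$ up to $\Reg(h)$, and satisfy there
\begin{equation}\label{jump}
\phi_i+\phi_j=2\kappa p^{1/2},\qquad
\partial_\nu(\phi_i+\phi_j)=-\tfrac23\kappa Hp^{1/2}.
\end{equation}
\item[(ii)] Near each point of $\Reg(h)$, $\phi_i$ and $\phi_j$ extend harmonically across the interface. With $\psi=(\phi_i-\phi_j)/2$ we have, uniformly there,
\[
(u_{i,\beta},u_{j,\beta})=\e g\,(P,Q)\Big(\frac{\ell+\e\psi}{\e g}\Big)+o(\e).
\]
Thus $\{u_{i,\beta}=u_{j,\beta}\}$ lies at signed distance $-\e\psi/p+o(\e)$ from $\Gamma$.
\item[(iii)] The energy has the expansion
\[
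\int_\Omega\sum_i|\nabla u_{i,\beta}|^2+\beta\sum_{i<j}u_{i,\beta}^2u_{j,\beta}^2
=\int_\Omega\sum_i|\nabla h_i|^2-\frac{8\kappa}{3}\,\e\int_{\Reg(h)}p^{3/2}\,d\cH^{n-1}+o(\e).
\]
\end{enumerate}
\end{thm}

We record two consequences of Theorem \ref{thm1}. The first gives a maximum principle for the distance between two solutions, up to a small error, and rates in other norms.

\begin{coro}\label{coro1}
Let $u,v$ be nonnegative solutions of \eqref{eq} in $B_2$, with $|u|,|v|\leq1$ and $\beta\geq1$. Then for every open $D\subset B_1$,
\[\sup_D|u-v|\leq\sup_{\partial D}|u-v|+C\beta^{-1/4}.\]
For $0<\alpha<1$, the map $h$ of Theorem \ref{thm1} also satisfies
\[\|u-h\|_{H^1(B_{1/2})}\leq C\beta^{-1/8},\qquad
\|u-h\|_{C^\alpha(B_{1/2})}\leq C\beta^{-(1-\alpha)/4}.\]
\end{coro}

\begin{coro}\label{coro2}
Let $u$ be a nonnegative solution of \eqref{eq} in $\R^n$ with $\beta=1$ and $|u(x)|\leq C(1+|x|)^d$. For each $R\geq1$ there is $h_R\in\cS(B_R)$ with $|u-h_R|\leq CR^{(d-1)/2}$ in $B_R$.
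\end{coro}

The exponent $1/4$ cannot be improved along any sequence whose limit has a regular interface point. Indeed, by \cite[Corollary 1.3]{W3} there are nearby points where $u_i=u_j\geq c\beta^{-1/4}$, and at these points $\dist(u,\Sigma)\geq c\beta^{-1/4}$.

The closest earlier work is Wang's harmonic approximation for two component entire solutions of linear growth \cite{W2}. Expansions in powers of $\beta^{-1/4}$ are known for particular solutions of two component Gross--Pitaevskii systems with a smooth interface: in one dimension \cite{AS}, in the radial case \cite{CS} and in planar domains \cite{KPV}. Those solutions are constructed by matched asymptotics. Rates of convergence for parabolic segregated systems are the subject of the preprint \cite{Par}. We know of no earlier sharp rate, or first order expansion, for arbitrary solutions of \eqref{eq} with a singular interface.

The proof has two parts. Near a flat interface we bend the profile into barriers and show that the error, suitably normalized, becomes harmonic. This follows the viscosity approach to improvement of flatness of Savin \cite{Sa} and De Silva \cite{DS}. Near $\Sing(h)$ we do not analyze the solution. Instead we apply the best constant in Theorem \ref{thm1} to small balls, where scaling produces a small factor because $h$ vanishes faster than linearly. Since $\Sing(h)$ has codimension two, these errors can be summed and absorbed. In particular no classification of singularities is needed.

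One expects the same results when reaction terms $f_i(u_i)$ are added to \eqref{eq}. We do not prove this: our barriers use four derivatives of $\ell$, which are then not always available.

\section{Proof of main results}

All solutions are nonnegative, and $\e=\beta^{-1/4}$. For an open set $D$ let
\[e(u,D):=\inf_{h\in\cS(D)}\sup_D|u-h|.\]

\begin{rmk}\label{scaling}
If $u$ solves \eqref{eq}, then $M^{-1}u(x_0+rx)$ solves it with parameter $\beta M^2r^2$. So Theorem \ref{thm1} amounts to the bound $e(u,B_{1/2})\leq C\e$ for solutions with $|u|\leq1$ in $B_1$.
\end{rmk}

We use the following results from the literature.

\begin{prop}\label{known}
\begin{enumerate}
\item[(a)] \cite{CTV,GS} Given Lipschitz $\Sigma$-valued data on the boundary of a bounded $C^2$ domain $D$, the Dirichlet energy has a $\Sigma$-valued minimizer, and it belongs to $\cS(D)\cap C(\overline D)$. Maps in $\cS(B_1)$ bounded by $1$ are uniformly Lipschitz in $B_{1/2}$.
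\item[(b)] \cite{SZ} Solutions of \eqref{eq} bounded by $1$ in $B_1$ are Lipschitz in $B_{1/2}$, uniformly in $\beta$.
\item[(c)] \cite{NTTV,TT,DWZ} A bounded sequence of solutions in a domain, with $\beta\to+\infty$, subconverges locally uniformly to a $\Sigma$-valued map $h$. If $h\not\equiv0$, then $\{h=0\}=\Reg(h)\cup\Sing(h)$. Near a point of $\Reg(h)$, after relabeling, $h=(\ell^+,\ell^-,0,\dots,0)$ with $\ell$ harmonic and $\nabla\ell\neq0$. The set $\Sing(h)$ is closed, of Hausdorff dimension at most $n-2$. For some $\gamma\in(0,1)$, $\sup_{B_r(x)}|h|\leq Cr^{1+\gamma}$ locally uniformly in $x\in\Sing(h)$.
\item[(d)] \cite{SZ2} Near a point of $\Reg(h)$ as in (c), $\sum_{j\geq3}u_j\leq Ce^{-c\beta^c}$.
\item[(e)] \cite{A} The singular set of a nonzero minimizer has locally finite $\cH^{n-2}$ measure.
\end{enumerate}
\end{prop}

The growth bound in (c) is the frequency gap combined with Almgren's monotonicity formula. The limit in (c) belongs to $\cS$, because $\widehat h_i$ is locally Lipschitz and is superharmonic off a closed $\cH^{n-1}$-null set. Part (e) is needed only for the uniqueness in Theorem \ref{thm3}.

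We will often use the standard estimate
\begin{equation}\label{decay}
f\geq0,\quad \Delta f\geq m^2f\ \text{ in }B_r(x)\quad\Longrightarrow\quad f(x)\leq Ce^{-cmr}\sup_{B_r(x)}f.
\end{equation}

The profile satisfies $0<P'<1$. The function $P$ at $-\infty$ and the function $P-t-\kappa$ at $+\infty$ are $O(e^{-ct^2})$, together with their derivatives; see \cite{BLWZ} and \eqref{decay}. The first integral is $P'^2+Q'^2-P^2Q^2=1$. Integrating $\frac12(P^2+Q^2)''=1+3P^2Q^2$ gives
\begin{equation}\label{kappa}
\int_\R P^2Q^2=\frac{2\kappa}{3}.
\end{equation}
Hence $\kappa>0$ and $t^+\leq P\leq t^++C$. Moreover
\begin{equation}\label{P}
PQ\leq P',\qquad P\leq C(1+|t|)P',\qquad P'\leq C(1+|t|)P.
\end{equation}
The first inequality holds because $(P'^2-P^2Q^2)'=-2P^2QQ'>0$. It implies the second for $t\leq0$, and for $t\geq0$ the second is clear. The third follows from the Harnack inequality and the gradient estimate on an interval of length $1/(1+|t|)$.

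The next fact is well known for harmonic maps into trees.

\begin{lem}\label{sub}
If $h,h'\in\cS(D)$, then $|h-h'|$ is subharmonic.
\end{lem}
\begin{proof}
On $\{h_i>0\}$ we have $h_i=\widehat h_i=-\widehat h_j$ for $j\neq i$, so $h_i$ is harmonic there. It suffices to work near a point where $h\neq h'$, say $h_i>h_i'$. There $|h-h'|=h_i-\widehat{h'}_i$, which is subharmonic.
\end{proof}

We begin with flat interfaces. Until the end of the proof of Proposition \ref{flat}, $u=u^k$ is a bounded sequence of solutions, with $\beta_k\to+\infty$ and limit $h$, and $x_0\in\Reg(h)$. The index $k$ is mostly omitted, and statements are meant for large $k$. Fix a ball $B$ centered at $x_0$ such that, near $\overline B$, the descriptions in (c) and (d) hold and the function $g$ of \eqref{g} is defined and positive.

Let $x\in B$ and $m=\max(u_1,u_2)(x)$. By (b), on $B_{cm}(x)$ one of these two components is at least $m/2$ and the other is at most $2m$. So \eqref{decay} gives $\min(u_1,u_2)(x)\leq Cme^{-cm^2/\e^2}$. With $\mu:=\e|\log\e|$ we get
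\begin{equation}\label{seg}
\max(u_1,u_2)\geq\mu\quad\Longrightarrow\quad\min(u_1,u_2)\leq\e^4.
\end{equation}

For a function $L$ put
\[\cP[L]=\e gP\Big(\frac L{\e g}\Big),\qquad \cQ[L]=\cP[-L],\qquad \Phi[L]=\cP[L]-\cQ[L].\]
Then $L^+\leq\cP[L]\leq L^++C\e$, and $\cP[L]$ is increasing and $1$-Lipschitz in $L$. The derivative of $\Phi$ in $L$ is $P'+|Q'|$, which is at least $1$ by the first integral. We can therefore define the \emph{phase} $z$ of $u$ by
\[w:=u_1-u_2=\Phi[z].\]
It satisfies $|z-w|\leq C\e$. Exchanging the two components changes the signs of $\ell$ and $z$ and leaves $g$ unchanged.

\begin{lem}\label{barrier}
Let $B'\subset B$ be a ball and $\eta>0$. Suppose $L=L_k\to\ell$ in $C^4(\overline{B'})$ and $\Delta L\leq-\eta\e$. Then there are $U,V\in C^2(\overline{B'})$, depending continuously on $L$, such that
\begin{enumerate}
\item[(i)] $U=\cP[L]+o(\e)$ and $V=\cQ[L]+o(\e)$ uniformly, $U\geq\e^3$, and $V<0$ on $\{L\geq\mu\}$;
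\item[(ii)] $\Delta U<\beta U(V^+)^2$ in $B'$, and $\Delta V>\beta V(U^2+\e^6)$ on $\{V\geq0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define $F$ by $F''(\tau)=\chi(\tau/3)$ and $F(0)=F'(0)=0$. With $\omega=\e^{1/3}$ and a constant $A_1$ to be chosen last, put
\[f=L-A_1\e\omega^2F(L/\omega).\]
Then $f\to\ell$ in $C^4$, $f-L=O(\e\omega)$, and
\begin{equation}\label{Df}
\Delta f\leq-\tfrac12\eta\e-cA_1\e\,1_{\{|f|\leq2\omega\}}.
\end{equation}
Since $f\to\ell$ in $C^4$, the constants $c,C$ in this proof do not depend on $A_1$.

Set $b[f]=\nabla f\cdot\nabla|\nabla f|/(6|\nabla f|^3)$. Harmonicity of $\ell$ gives $\partial_\nu p=-Hp$, so $b[\ell]=-H/(6p)$. Thus \eqref{g} says exactly that
\[1/g=|\nabla\ell|^{-1/2}\big(1+b[\ell]\ell+b_0\ell^2\big)\]
for some smooth function $b_0$. With $\sigma=(f^2+\e^2)^{1/2}$ and a large constant $A$, define
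\[1/\tilde g=|\nabla f|^{-1/2}\big(1+b[f]f+b_0f^2+Af\sigma\chi(f/\omega)\big).\]
Without the last term, $\tilde g$ would converge in $C^2$ to the harmonic function $g$. The last term is bounded in $C^2$ and tends to zero uniformly. Hence
\begin{equation}\label{Dg}
\tilde g\to g\ \text{ uniformly},\qquad|\Delta\tilde g|\leq C1_{\{|f|\leq2\omega\}}+o(1).
\end{equation}
Put $s=f/\tilde g$, $t=s/\e$, and
\[U_0=\e\tilde gP(t),\quad V_0=\e\tilde gQ(t),\qquad U=U_0+\e^3,\quad V=V_0-\e^3.\]
The derivative of $U_0$ with respect to $\tilde g$ is $\e(P-tP')=O(\e)$, and likewise for $V_0$. So (i) holds. A direct computation gives
\begin{equation}\label{err}
\Delta U_0-\beta U_0V_0^2=P'\Delta f+\e(P-tP')\Delta\tilde g+\e^{-1}\tilde g^3P''\,\Theta,
\qquad\Theta:=\frac{|\nabla s|^2}{\tilde g^2}-1.
\end{equation}

{\bf Case 1.} $|f|\leq\omega$. Here
\[|\nabla f|^{1/2}\nabla s=\Big(1+2b[f]f+2Af\sigma+A\frac{f^3}{\sigma}\Big)\nabla f-\frac{f\,\nabla|\nabla f|}{2|\nabla f|}+O(f^2).\]
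The terms of $\Theta$ that are linear in $f$ cancel by the choice of $b$, and
\[\Theta=6Af\sigma+2Af^3/\sigma+O(f^2).\]
The constant in $O(f^2)$ is independent of $A$, since $A\sigma\leq1$ for large $k$. Fix $A$ larger than this constant. The last term of \eqref{err} is then $\e\lambda(x)\,t(1+|t|)P''$, with $c\leq\lambda\leq C$.

For $t\leq-1$ we have $|P-tP'|\leq Ct^2P$ by \eqref{P}, and $P''\geq t^2P$. So for a large constant $T$ and $t\leq-T$, the last term of \eqref{err} is negative and dominates the middle one. For $t\geq-T$ both terms are at most $C\e P'$ in absolute value. The same reasoning applies to $V_0$, with $-t$ in place of $t$. We obtain
\begin{align*}
\Delta U_0-\beta U_0V_0^2&\leq P'(t)(\Delta f+C\e),\\
\Delta V_0-\beta V_0U_0^2&\geq-P'(-t)(\Delta f+C\e).
\end{align*}
By \eqref{P} and $\e|t|\leq C$,
\begin{align*}
\beta U_0V_0^2-\beta U(V^+)^2&\leq2\e\tilde g^2PQ\leq C\e P'(t),\\
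\beta V^+(U^2+\e^6)-\beta V_0U_0^2&\leq2\e\tilde g^2PQ+2\e^3\tilde gQ\leq C\e P'(-t).
\end{align*}
Now (ii) follows from \eqref{Df} if $A_1$ is large.

{\bf Case 2.} $|f|>\omega$. Here $|t|\geq c\e^{-2/3}$, so $P''(\pm t)$, $P(-|t|)$ and $P'(-|t|)$ are smaller than any power of $\e$. If $f>\omega$, then $V<0$, and \eqref{Df}--\eqref{err} give $\Delta U\leq-\eta\e/8$ for large $A_1$. If $f<-\omega$, the same computation gives $\Delta V\geq\eta\e/8$, whereas $\beta V(U^2+\e^6)\leq C\e^2$. In this region also $\Delta U=o(1)$, whereas $\beta UV^2\geq\omega^2/(4\e)$.
\end{proof}

These barriers give a comparison principle for the phase.

\begin{lem}\label{comparison}
Let $B_r(x_1)\subset B$ be a ball whose boundary is transversal to $\{\ell=0\}$. Let $L$ be as in Lemma \ref{barrier} on this ball, with $z\leq L-\eta\e$ on $\partial B_r(x_1)$. Then, uniformly in $B_{r/2}(x_1)$,
\[u_1\leq\cP[L]+o(\e),\qquad u_2\geq\cQ[L]-o(\e),\qquad z\leq L+o(\e).\]
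\end{lem}
\begin{proof}
Let $(U,V)$ be the barriers of any function $L'$ admissible in Lemma \ref{barrier}. We claim that $u_1<U$ and $u_2>V$ at each point where
\begin{equation}\label{crit}
z\leq L'-\eta\e,\qquad\text{and either }\ |w|\geq2\mu\ \text{ or }\ L'\geq4\mu.
\end{equation}
There are three cases, each using \eqref{seg}.
\begin{itemize}
\item If $w\geq2\mu$, then $L'\geq\mu$, so $V<0$. Also $u_1\leq w+\e^4\leq\Phi[L']-\eta\e+\e^4<U$.
\item If $w\leq-2\mu$, then $u_1\leq\e^4<U$. When $L'>-\mu$ we have $V<2\mu\leq u_2$. When $L'\leq-\mu$ we have $u_2\geq-\Phi[L']+\eta\e=V+\eta\e+o(\e)$.
\item If $|w|<2\mu$, then $L'\geq4\mu$, so $u_1<3\mu<U$ and $V<0$.
\end{itemize}

To arrange the second condition of \eqref{crit} on the sphere, we add a small harmonic function. Let $Y=\partial B_r(x_1)\cap\{|L|\leq4\mu\}$. Take a smooth function on the sphere with values in $[0,7\mu]$, equal to $7\mu$ on $Y$, supported within distance $\e^{1/6}$ of $Y$, and with $C^5$ norm at most $C\mu\e^{-5/6}$. Let $\zeta$ be its harmonic extension. Then $\zeta\to0$ in $C^4(\overline{B_r(x_1)})$. By transversality the support of the data has area at most $C\e^{1/6}$. Hence
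\[0\leq\zeta\leq C\mu\e^{1/6}=o(\e)\quad\text{in }B_{r/2}(x_1).\]

Consider $L'=L+\zeta+a$ for $0\leq a\leq a_k:=\sup|z-L|+8\mu$. Since $a_k\to0$, Lemma \ref{barrier} applies uniformly in $a$. At a point of the sphere with $|w|<2\mu$ we have $L\geq z\geq-3\mu$, and so $L+\zeta\geq4\mu$. Thus \eqref{crit} holds on the sphere for all $a$. For $a=a_k$ it holds in the whole closed ball.

Now decrease $a$. Suppose that the inequalities $u_1<U$, $u_2>V$ fail for a first value of $a$. Then $u_1\leq U$ and $u_2\geq V^+$, and one of the two pairs touches at an interior point. If $u_1=U$ there, then
\[\Delta U\geq\Delta u_1\geq\beta U(V^+)^2.\]
If $u_2=V$ there, then $V\geq0$ and, by (d),
\[\Delta V\leq\Delta u_2\leq\beta V(U^2+\e^6).\]
Both contradict Lemma \ref{barrier}. So the inequalities hold for $a=0$, which gives the first two assertions. Subtracting them gives $\Phi[z]\leq\Phi[L]+o(\e)$, and the third follows.
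\end{proof}

\begin{prop}\label{flat}
Suppose $\e_k\leq\delta_k\to0$ and $e(u^k,B_\rho(x_0))=O(\delta_k)$ for some $\rho>0$. Then on a smaller ball centered at $x_0$ there are harmonic functions $\ell_k$ such that, uniformly,
\[u^k=(\cP[\ell_k],\cQ[\ell_k],0,\dots,0)+o(\delta_k).\]
\end{prop}
\begin{proof}
We may assume $B_\rho(x_0)\subset B$. The smaller ball will depend only on $\ell$ and $\rho$, so we are free to pass to subsequences.

Take $h'\in\cS(B_\rho(x_0))$ with $|u-h'|\leq C\delta$. By (d), $\sum_{j\geq3}h'_j\leq C\delta$. Let $\ell'$ be harmonic in $B_{\rho/2}(x_0)$ with boundary values $h_1'-h_2'$. The maximum principle gives
\[\ell'-C\delta\leq\widehat{h'}_1\leq h_1'-h_2'\leq-\widehat{h'}_2\leq\ell'+C\delta.\]
So $\ell'\to\ell$ smoothly in the interior, and the functions $\xi_k=(z-\ell')/\delta$ are bounded.

On compact subsets of $\{\ell\neq0\}$ we have $z=w-\kappa\e g\operatorname{sign}\ell+o(\e)$, and $\Delta w=o(\e)$ by \eqref{decay}. Hence along a subsequence $\xi_k$ converges there, locally uniformly, to a harmonic function. Define the relaxed limits
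\[\overline\xi(x)=\limsup_{k\to\infty,\,y\to x}\xi_k(y),\qquad
\underline\xi(x)=\liminf_{k\to\infty,\,y\to x}\xi_k(y).\]

We show that the upper semicontinuous function $\overline\xi$ is subharmonic. Only points $x_1$ with $\ell(x_1)=0$ need attention. For small $r$, $\partial B_r(x_1)$ is transversal to $\{\ell=0\}$. Let $\varphi$ be harmonic in $B_r(x_1)$, smooth up to the boundary, with $\varphi>\overline\xi$ on the boundary. For small $\eta$ and large $k$ we have $\xi_k\leq\varphi-\eta$ there. Lemma \ref{comparison} applies to
\[L=\ell'+\delta\big(\varphi+\eta(r^2-|x-x_1|^2)\big)\]
and gives $\overline\xi(x_1)\leq\varphi(x_1)+\eta r^2$. Letting $\eta\to0$, and letting the boundary values of $\varphi$ decrease to $\overline\xi$, we get the sub-mean value inequality.

By symmetry $\underline\xi$ is superharmonic. So $\overline\xi-\underline\xi$ is nonnegative, subharmonic and zero almost everywhere, and therefore zero. It follows that $\xi_k$ converges locally uniformly to a harmonic function $\xi$.

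Put $\ell_k=\ell'+\delta\xi$, so that $z=\ell_k+o(\delta)$. Apply Lemma \ref{comparison} on a small ball $B_r(x_0)$ to $L=\ell_k+\eta\delta(2+r^2-|x-x_0|^2)$. This gives $u_1\leq\cP[\ell_k]+C\eta\delta$ and $u_2\geq\cQ[\ell_k]-C\eta\delta$ in $B_{r/2}(x_0)$. The opposite bounds follow by symmetry, and $\eta$ is arbitrary.
\end{proof}

Two more lemmas are needed to pass from local approximations to a global one.

\begin{lem}\label{patch}
Let $D$ be bounded and open. Let $u$, $h$ and $\Psi\geq0$ be continuous on $\overline D$, with $h\in\cS(D)$. Suppose that for each $x\in D$ there are $r>0$ and $a\in(0,A]$ such that
\[e(u,B_r(x)\cap D)<a,\qquad-\Delta\Psi\geq4na/r^2\ \text{ in }B_r(x)\cap D.\]
Then $|u-h|\leq\sup_{\partial D}|u-h|+2A+\Psi$ in $D$.
\end{lem}
\begin{proof}
Let $m$ be the maximum of $|u-h|-\Psi$. We may assume that it is attained at some $x\in D$. Choose $h'\in\cS(B_r(x)\cap D)$ with $|u-h'|\leq a'<a$. By Lemma \ref{sub}, the function
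\[y\mapsto|h'-h|(y)-\Psi(y)-2a|y-x|^2/r^2\]
is subharmonic in $B_r(x)\cap D$. Its value at $x$ is at least $m-a'$. Its upper limits on $\partial B_r(x)$ are at most $m+a'-2a<m-a'$. Its upper limits on $\partial D$ are at most $\sup_{\partial D}|u-h|+a'$. The maximum principle gives $m\leq\sup_{\partial D}|u-h|+2a'$.
\end{proof}

\begin{lem}\label{cover}
Let $n-2<m<n$, and let $Z\subset\overline{B_{1/2}}$ be compact with $\cH^m(Z)=0$. For every $\eta>0$, $Z$ can be covered by finitely many balls $B_{r_j}(x_j)$, with $x_j\in Z$ and $r_j<\eta$, so that the Green potential in $B_1$ of
\[f=\sum_jr_j^{m-n}1_{B_{2r_j}(x_j)}\]
is at most $\eta$.
\end{lem}
\begin{proof}
Given $\tau>0$, cover $Z$ by finitely many dyadic cubes $I_j$ whose sides satisfy $\sum l(I_j)^m\leq\tau$. Among all covers by dyadic cubes no smaller than the smallest of these, take one that minimizes the sum. Then every cube meets $Z$, and for every dyadic cube $I$,
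\[\sum_{I_j\subset I}l(I_j)^m\leq l(I)^m.\]
Choose $x_j\in I_j\cap Z$ and $r_j=2\sqrt n\,l(I_j)$.

Consider $\int_{B_s(x)}f$. By the last inequality, the indices with $r_j\leq s$ contribute at most $Cs^m$. For each larger dyadic size only boundedly many balls meet $B_s(x)$, and each contributes at most $Cr_j^{m-n}s^n$. These terms also sum to at most $Cs^m$. Since $\int f\leq C\tau$, the potential is at most
\[C\int_0^4\min(s^m,\tau)\,s^{1-n}\,ds.\]
This tends to zero with $\tau$, because $m>n-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\Lambda(T)$ be the supremum of $\beta^{1/4}e(u,B_{1/2})$ over all solutions with $|u|\leq1$ in $B_1$ and $\beta\leq T$. It is nondecreasing, and $\Lambda(T)\leq T^{1/4}$. We must show that it is bounded.

Suppose it is not. Choose solutions $u^k$ with $\beta_k\leq k$ and
\[\delta_k:=e(u^k,B_{1/2})\geq\tfrac12\Lambda(k)\e_k.\]
Then $\e_k=o(\delta_k)$ and $\beta_k\to+\infty$. Along a subsequence $u^k\to h\in\cS(B_1)$ locally uniformly, and so $\delta_k\to0$. Rescaling from a ball $B_{2r}(x)\subset B_1$ as in Remark \ref{scaling} does not increase the parameter. Hence the definition of $\Lambda(k)$ gives
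\begin{equation}\label{self}
e(u^k,B_r(x))\leq2\delta_k\Big(\frac1{2r}\sup_{B_{2r}(x)}|u^k|\Big)^{1/2}.
\end{equation}
Let $Z=\Sing(h)\cap\overline{B_{1/2}}$, with $Z=\emptyset$ if $h\equiv0$.

{\bf Claim.} Each $x\in\overline{B_{1/2}}\setminus Z$ has a neighborhood $D$ with $e(u^k,D)=o(\delta_k)$.

If $h\equiv0$, this follows from \eqref{self}. If $h_i(x)>0$, then by \eqref{decay} the other components and $\Delta u_i^k$ are $o(\e_k)$ near $x$, and we replace $u_i^k$ by its harmonic extension. If $x\in\Reg(h)$, then \eqref{self} allows us to use Proposition \ref{flat}. It shows that $u^k$ is within $C\e_k+o(\delta_k)$ of $(\ell_k^+,\ell_k^-,0,\dots,0)\in\cS$. This proves the claim.

Fix a small $\eta>0$. Apply Lemma \ref{cover} with $m=n-2+\gamma/2$, and call the potential $\Psi$. By \eqref{self} and Proposition \ref{known}(c), for large $k$ and all $j$,
\[e(u^k,B_{2r_j}(x_j))<C_0\delta_kr_j^{\gamma/2},\]
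where $C_0$ does not depend on $\eta$. By the claim and compactness, there are $\rho>0$ and $a_k=o(\delta_k)$ such that $e(u^k,B_\rho(x))<a_k$ for all $x\in\overline{B_{1/2}}\setminus\bigcup_jB_{r_j}(x_j)$. So the hypotheses of Lemma \ref{patch} hold in $B_{1/2}$ with
\[\Psi_k=4nC_0\delta_k\Psi+2a_k\rho^{-2}(1-|x|^2),\qquad A_k=C_0\delta_k\eta^{\gamma/2}+a_k.\]

The map $\pi(y)=(\widehat y_1^+,\dots,\widehat y_N^+)$ is a Lipschitz retraction of $[0,\infty)^N$ onto $\Sigma$. Hence $|u^k-\pi(u^k)|\leq C\dist(u^k,\Sigma)\leq CA_k$ on $\overline{B_{1/2}}$. Let $h^k\in\cS(B_{1/2})$ have boundary values $\pi(u^k)$. Lemma \ref{patch} yields
\[\delta_k\leq\sup_{B_{1/2}}|u^k-h^k|\leq CA_k+\sup\Psi_k\leq C\eta^{\gamma/2}\delta_k+o(\delta_k),\]
with $C$ independent of $\eta$. For small $\eta$ this is a contradiction.
\end{proof}

We turn to the Dirichlet problem. From now on $d(x)=\dist(x,\partial\Omega)$, and constants depend on $\Omega$ and $h$.

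\begin{proof}[Proof of Theorem \ref{thm2}]
Write $u=u_\beta$ and $E=\sup|u-h|=\lambda\e$. The components are subharmonic, so $E\leq C$. We may therefore assume that $\e$ is small and $\lambda\geq2$.

{\bf Step 1.} If $d(x)\leq\e$, then $|u-h|(x)\leq E/2+C\e\log^3\lambda$.

Let $x_0$ be the boundary point nearest to $x$, say with $h(x_0)=(m,0,\dots,0)$. Put $S=\sum_{j\geq2}u_j$ and $R=K\e$, where $K$ is large. By the exterior sphere condition, for $s\leq\rho\leq C$ the part of $\partial(\Omega\cap B_\rho(x_0))$ outside $B_s(x_0)$ has harmonic measure at most $C|y-x_0|/s$ at $y$.

The function $S$ is subharmonic, and $S(y)\leq C|y-x_0|$ on $\partial(\Omega\cap B_E(x_0))$. If $R<E$, it follows that in $\Omega\cap B_R(x_0)$
\[S\leq C\int_0^E\min(1,R/s)\,ds\leq CR\log\lambda.\]
If $R\geq E$, the bound $S\leq CR\log\lambda$ is immediate. Next, \eqref{eq} gives
\[\Delta\widehat u_1\leq\beta u_1S(S-u_1)\leq\beta S^3.\]
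Both $u_1$ and $\widehat u_1$ are within $CR$ of $m$ on $\partial\Omega\cap B_R(x_0)$, and within $CR+E$ of $m$ on $\Omega\cap\partial B_R(x_0)$. The latter set has harmonic measure at most $C/K$ at $x$. Hence
\[m-CR-\frac{CE}K-C\beta R^5\log^3\lambda\leq\widehat u_1(x)\leq u_1(x)\leq m+CR+\frac{CE}K.\]
Since $\beta R^5=K^5\e$, Step 1 follows by fixing $K$ large.

{\bf Step 2.} For $x\in\Omega$ and $d=d(x)$,
\[e(u,B_{d/8}(x))\leq C\e(E/d)^{1/2}+C\e\,1_{\{\dist(x,\Gamma)<d\}}.\]

If $\dist(x,\Gamma)<d$, then $|u|\leq Cd+E$ in $B_d(x)$, and we apply Theorem \ref{thm1}. Otherwise one component of $h$, say $h_1$, is positive and harmonic in $B_d(x)$. By the Harnack inequality, either $h_1\leq CE$ or $h_1\geq2E$ throughout $B_{d/2}(x)$. In the first case we apply Theorem \ref{thm1} again.

In the second case $u_1\geq E\geq S$. So $\Delta S\geq\beta E^2S$ and $0\leq\Delta u_1\leq\Delta S$. On $B_{d/8}(x)$, the function $u_1$ then differs from its harmonic extension by at most $\sup S$. On that ball \eqref{decay} gives
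\[S\leq CEe^{-cEd/\e^2}\leq C\e(E/d)^{1/2}.\]

{\bf Step 3.} Let $W=\{y\in\Omega:\dist(y,\Gamma)<2d(y)\}$. Let $\Psi$ be the Green potential in $\Omega$ of
\[C_1\e\big(E^{1/2}d^{-5/2}+d^{-2}1_W\big)1_{\{d>\e/2\}}.\]
By Step 2, if $C_1$ is large then Lemma \ref{patch} applies in $\{d>\e\}$, with $A=C\e\lambda^{1/2}$.

To bound $\Psi$, put $T_t=\{t<d\leq2t\}$. For $s\geq c\max(t,d(x))$, the smoothness of $\partial\Omega$ and \eqref{trans} give
\begin{equation}\label{vol}
|T_t\cap B_s(x)|\leq Cts^{n-1},\qquad|T_t\cap W\cap B_s(x)|\leq Cts^{n-1}(t/s)^\theta.
\end{equation}
The Green function satisfies $G(x,y)\leq Cd(x)d(y)|x-y|^{-n}$, and its integral over $B_{d(x)/2}(x)$ is at most $Cd(x)^2$. Summing over dyadic annuli around $x$, we find
\[\int_{T_t}G(x,y)\,dy\leq Ct^2,\qquad
\int_{T_t\cap W}G(x,y)\,dy\leq Ct^2\min\Big(\frac t{d(x)},\frac{d(x)}t\Big)^\theta.\]
Summing over dyadic $t\geq\e/4$ gives $\Psi\leq C\e\lambda^{1/2}+C\e$. Lemma \ref{patch} and Step 1 now yield
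\[\lambda\leq\lambda/2+C\log^3\lambda+C\lambda^{1/2},\]
so $\lambda\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We first show that at any $x\in\Omega$, with $i$ chosen so that $h_i(x)=|h(x)|$,
\begin{equation}\label{tail}
\e^{-1}\sum_{j\neq i}u_j+\e\sum_j\Delta u_j\leq Ce^{-c|h|^2/\e^2}.
\end{equation}
If $m:=|h(x)|\leq C\e$, this follows from Theorem \ref{thm2}. Otherwise, in $\Omega\cap B_{cm}(x)$ we have $m/2\leq u_i\leq2m$. The other components are at most $C\e$ there, and they vanish on $\partial\Omega\cap B_{cm}(x)$. Extend them by zero and use \eqref{decay}, and then \eqref{eq}.

{\bf Proof of (i) and (ii).} By Theorem \ref{thm2} and \eqref{tail}, along a subsequence $\e^{-1}(u_i-h_i)$ converges locally uniformly in $\Omega_i$ to a bounded harmonic function $\phi_i$. Near a boundary point where $h_i>0$, the usual barrier gives $|u_i-h_i|\leq C\e d$, so $\phi_i$ vanishes there.

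Near a point of $\Reg(h)$, apply Proposition \ref{flat} with $\delta_k=\e_k$. The harmonic functions $(\ell_k-\ell)/\e_k$ are bounded, so they subconverge to a harmonic function $\psi$. The asymptotics of $P$ give
\[\phi_i=\psi+\kappa g\ \text{ in }\{\ell>0\},\qquad\phi_j=-\psi+\kappa g\ \text{ in }\{\ell<0\}.\]
With \eqref{g}, this proves \eqref{jump} and (ii) along the subsequence.

It remains to prove uniqueness, which also gives convergence of the whole family. Let $(\xi_i)$ be the difference of two solutions of the problem in (i). Near $\Reg(h)$, the function equal to $\xi_i$ on one side and to $-\xi_j$ on the other is harmonic. Hence the function equal to $|\xi_i|$ in each $\Omega_i$ is bounded and subharmonic in $\Omega\setminus\Sing(h)$.

By Proposition \ref{known}(a) and Lemma \ref{sub}, $h$ is a minimizer. So $\Sing(h)$ is polar by (e), and it is removable. The resulting subharmonic function tends to zero on $\partial\Omega\setminus\Gamma$, and $\cH^{n-1}(\Gamma\cap\partial\Omega)=0$ by \eqref{trans}. Therefore it vanishes.

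{\bf Proof of (iii).} Let $\varpi_\beta=\sum_i(\Delta u_i+\Delta h_i)$, a nonnegative measure. Testing with a cutoff function gives
\[\varpi_\beta(B_{d/2}(x))\leq Cd^{n-2}\big(\e+d\,1_{\{\dist(x,\Gamma)<d\}}\big),\qquad d=d(x).\]
For $\Delta h_i$ the same holds without the term $\e$. By \eqref{vol}, $\Delta h_i$ has mass at most $Ct^\theta$ in $\{d<t\}$, and
\[\varpi_\beta(\{K\e<d<t\})\leq C/K+Ct^\theta.\]
For fixed $K$, \eqref{tail} and $\cH^{n-1}(\Gamma\cap\partial\Omega)=0$ show that $\int_{\{d\leq K\e\}}\Delta u_i\to0$. Thus $\limsup\varpi_\beta(\{d<t\})\leq Ct^\theta$. On compact subsets of $\Omega$, the Lipschitz bounds give $\varpi_\beta(B_r)\leq Cr^{n-1}$. Since $\cH^{n-1}(\Sing(h))=0$, no mass of $\varpi_\beta$ concentrates on $\partial\Omega\cup\Sing(h)$.

We have $u_i-h_i\in H_0^1(\Omega)$. Integrating by parts, the difference of the two energies is $\e\,m_\beta(\Omega)$, where
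\[m_\beta=\frac1\e\Big(\beta\sum_{i<j}u_i^2u_j^2-\sum_i(u_i-h_i)(\Delta u_i+\Delta h_i)\Big).\]
Since $\beta u_i^2u_j^2\leq\min(u_i,u_j)(\Delta u_i+\Delta u_j)$, Theorem \ref{thm2} gives $|m_\beta|\leq C\varpi_\beta$. So it suffices to find the limit of $m_\beta$ locally in $\Omega\setminus\Sing(h)$. Off $\Gamma$ it is zero, by \eqref{tail}.

Near $\Reg(h)$ we have $\Delta h_i=\Delta h_j=p\,\cH^{n-1}|_\Gamma$. For $y\in\Gamma$ put $a=\psi(y)/g(y)$, and use the coordinates $x=y+\e(t-a)\nu(y)/g(y)$. By (ii), \eqref{tail} and dominated convergence, the limit is $J\,p^{3/2}\cH^{n-1}|_\Gamma$, with
\[J=\int_\R\Big(P^2Q^2-\big(P-(t-a)^+\big)P''-\big(Q-(t-a)^-\big)Q''\Big)dt-P(a)-Q(a).\]
Now $PP''=QQ''=P^2Q^2$, and
\[\int_\R(t-a)^+P''=P(a)-a-\kappa,\qquad\int_\R(t-a)^-Q''=Q(a)+a-\kappa.\]
By \eqref{kappa}, $J=-\int_\R P^2Q^2-2\kappa=-8\kappa/3$.
\end{proof}

Only the corollaries remain.

\begin{proof}[Proof of Corollary \ref{coro1}]
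Approximate $u$ and $v$ by $h,h'\in\cS(B_1)$ as in Theorem \ref{thm1}. Then $|u-v|$ is within $C\e$ of the subharmonic function $|h-h'|$, which gives the first estimate. The H\"older estimate follows by interpolating between Theorem \ref{thm1} and the Lipschitz bounds in Proposition \ref{known}(a),(b). For $f=u_i-h_i$ and a cutoff function $\chi\geq0$,
\[\int\chi|\nabla f|^2=\frac12\int f^2\Delta\chi-\int\chi f\Delta f\leq C\e^2+C\e\int\chi(\Delta u_i+\Delta h_i)\leq C\e.\qedhere\]
\end{proof}

Corollary \ref{coro2} is Theorem \ref{thm1} with $\beta=1$.

\end{document}
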